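\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sA}{\mathsf{A}}

\begin{document}

\title[Inhomogeneous critical metrics]{Inhomogeneous critical metrics of the $L^2$-norm of curvature on hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this article we show that critical metrics of the volume-normalized $L^2$-norm of the curvature
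tensor on closed three-manifolds need not be locally homogeneous, even when the manifold is hyperbolic.
We construct closed hyperbolic three-manifolds with any prescribed number of critical metrics of
non-constant scalar curvature, whose critical values are distinct and arbitrarily close to the minimum.
The metrics come from a mountain pass between a hyperbolic tube and a cusp, which we glue into
a family of collapsing tubes.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A classical way to look for a best metric on a closed manifold is to study the critical points of the
$L^2$-norm of the curvature tensor (cf. \cite[Chapter 4]{Be87}). In dimension $3$ its scale invariant form is
\begin{equation}\label{eq F}
\cF(g) = \Vol(M,g)^{1/3}\int_M |\Rm_g|^2\, dV_g .
\end{equation}
Metrics of constant curvature are critical. The variational theory of $\cF$ was developed by Anderson
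(\cite{An97}), and its gradient flow, the volume-normalized $L^2$ curvature flow, has been studied by
Streets (\cite{St13a, St13b}). On a closed hyperbolic manifold the hyperbolic metric minimizes $\cF$.
This follows from Perelman's work (see \cite[(2.17)]{An06a}) and the H\"older inequality.

The question of the rigidity of critical metrics of $\cF$ was raised by Anderson
(\cite[\S 6]{An97}; see also \cite[\S 1]{Ca15}). Lamontagne (\cite{La98}) found a critical Berger metric on
$S^3$, so the curvature need not be constant. In the positive direction, Gursky and Viaclovsky (\cite{GV15})
studied the local rigidity and stability of space forms, and Catino (\cite{Ca15}) proved rigidity under a
pinching condition. Complete critical metrics of the unnormalized functional are flat, by Anderson
(\cite{An01}) when the scalar curvature is nonnegative and by Catino, Mastrolia and Monticelli
(\cite{CMM23}) in general. Inhomogeneous critical metrics of certain quadratic functionals have been glued together in
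dimension $4$ (\cite{GV16}). But as far as we know, every previously known critical metric of $\cF$ on a closed
three-manifold is locally homogeneous. Two forms of the rigidity question therefore remain.
Is every critical metric locally homogeneous? On a hyperbolic manifold, is the hyperbolic
metric the only critical one, up to scaling and isometry?

\vskip .1cm
In this article we answer both questions in the negative.

\begin{theorem}\label{thm main}
For every $J \in \mathbb{N}$ and $\epsilon>0$ there is a closed orientable hyperbolic three-manifold
$(M,g_0)$ which carries smooth critical metrics $g_1,\dots,g_J$ of $\cF$, each of non-constant scalar
curvature, such that
\[
\cF(g_0)<\cF(g_1)<\cdots<\cF(g_J)<(1+\epsilon)\cF(g_0).
\]
\end{theorem}

These metrics are stationary under the volume-normalized $L^2$ curvature flow. Hence no condition
$\cF(g)<(1+\epsilon)\inf\cF$, with $\epsilon$ independent of the manifold, makes that flow converge to the
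hyperbolic metric.

We deduce Theorem \ref{thm main} from a result on orbifolds. In \S \ref{subsec groups} we describe a compact
Coxeter polyhedron $D_N\subset\HH$ with an edge of dihedral angle $\pi/N$ and length $\ell_N\asymp 1/N$.
Let $\Gamma_N$ be its reflection group, let $\Gamma_*\subset\Gamma_N$ be the stabilizer of the line containing
this edge, and put $\omega_N=\pi\ell_N/N$. We call a group $\Gamma$ \emph{admissible} if
$\Gamma_*\subset\Gamma\subset\Gamma_N$ and $\Gamma$ has finite index in $\Gamma_N$.

\begin{theorem}\label{thm orbifold}
There are $N_0$ and $\lambda>0$ such that for every $N\ge N_0$ and every admissible $\Gamma$ there is a smooth
$\Gamma$-invariant metric $g$ on $\HH$ with the following properties. Its scalar curvature is not constant.
On every closed manifold covering $\HH/\Gamma$ it is critical for $\cF$ and $\cF(g)=12\Vol(g)^{4/3}$. Moreover
\begin{equation}\label{eq volume excess}
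\lambda\omega_N\le \Vol(\HH/\Gamma,g)-\Vol(\HH/\Gamma,g_0)\le \tfrac53\lambda\omega_N .
\end{equation}
\end{theorem}

The idea is to replace the hyperbolic tube around the edge by a second critical filling. Among
rotation and translation invariant fillings, the tube has renormalized energy $-1$. Fillings which develop a
long thin neck approximate a cusp, and their energy tends to $0$. We show that a barrier of positive height
separates the two, and apply the mountain pass theorem (\cite{AR73}).
Collapsing might destroy the compactness needed here. We exclude it by a sum of squares identity
together with the scaling of the two Killing directions.

Gluing an invariant filling into a hyperbolic manifold goes back, for Einstein metrics, to Anderson
(\cite{An06b}) and Bamler (\cite{Ba12}). In contrast to their setting, our filling is not explicit, and we do not
know that it is nondegenerate or isolated. We use the collapse of the tube to control the non-invariant modes,
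and we transplant the mountain pass itself. As in \cite{St13b}, estimates in collapsed regions are made on a cover.
The gauge is fixed with DeTurck's vector field (\cite{De83}).

\vskip .1cm
The article is organized as follows. In \S \ref{sect prelim} we set up a gauge fixed functional and
prove estimates which are uniform in $N$ and $\Gamma$. In \S \ref{sect mountain} we carry out the mountain pass for
invariant metrics. In \S \ref{sect gluing} we do the gluing and prove Theorems \ref{thm orbifold} and \ref{thm main}.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The gauge fixed functional: stability and regularity}\label{sect prelim}

In this section we introduce the functionals and the function spaces. The letters $c$ and $C$ denote positive
constants which may change from line to line and never depend on $N$ or $\Gamma$.

\subsection{The functional $\cE$}
Let $S$ be the scalar curvature, $G=\operatorname{Rc}-\frac S2 g$ and $P=G-g$. In dimension $3$ we have
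$|\Rm|^2=4|G|^2$, and $P=0$ exactly when $g$ has curvature $-1$. We work with
\begin{equation}\label{eq E}
\cE(g)=\int_M(|G|^2+1)\,dV=\int_M(|P|^2-S-2)\,dV .
\end{equation}

\begin{lemma}\label{lem E}
Let $g$ be a smooth critical point of $\cE$ on a closed three-manifold. Then $g$ is critical for $\cF$,
$\cE(g)=4\Vol(g)$ and $\cF(g)=12\Vol(g)^{4/3}$. If $S$ is constant, then so is $|P|$.
\end{lemma}

\begin{proof}
Under the variation $2fg$ we have $\delta G=(\Delta f)g-\nabla^2f$. Since $G$ is divergence-free,
$\delta\cE=\int f(3-|G|^2-\Delta S)\,dV$. Hence $\Delta S=3-|G|^2$ and $\int|G|^2dV=3\Vol(g)$.
This gives the two formulas, and it shows that $d\cF=4\Vol^{1/3}d\cE$ at $g$. If $S$ is constant, then
$|G|^2=3$ and $|P|^2=|G|^2+S+3$ is constant.
\end{proof}

\subsection{A family of reflection groups}\label{subsec groups}
We write the metric of $\HH$ as
\[
g_0=dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2 ,
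\]
and call $\{r=0\}$ the axis. For large $N$ define $R=R_N$ and $\ell=\ell_N$ by
$\cosh R\,\sin\frac\pi N=\sinh R\,\sinh\ell=\frac12$. Then $e^R\asymp N$ and $\ell\asymp1/N$. Let
\[
D_N=\{0\le\theta\le\pi/N,\ \ 0\le z\le\ell,\ \ \tanh r\cos\theta\le\tanh R\cosh z\}.
\]
In the hyperboloid model, with points $(\cosh r\cosh z,\cosh r\sinh z,\sinh r\cos\theta,\sinh r\sin\theta)$,
the five faces have outward unit normals
\begin{gather*}
(0,0,0,-1),\quad (0,0,-\sin\tfrac\pi N,\cos\tfrac\pi N),\quad (0,-1,0,0),\\
(\sinh\ell,\cosh\ell,0,0),\quad(\sinh R,0,\cosh R,0).
\end{gather*}
The first two faces meet at angle $\pi/N$. The fifth meets the second and the fourth at angle $\pi/3$.
The third and the fourth are disjoint, and all other pairs are orthogonal.
The maximum of $\cosh r$ on $D_N$ is $\sqrt2\cosh R\cos\frac\pi N$, so $r\le R+1$ on $D_N$.
Thus $D_N$ is a compact Coxeter polyhedron. By Poincar\'e's theorem (\cite[\S 7.1]{Ra06}) it is a fundamental
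domain for the group $\Gamma_N$ generated by the reflections in its faces.

Let $\Gamma_*$ be generated by the first four reflections. The polyhedron contains the sector
$[0,R]\times[0,\pi/N]\times[0,\ell]$, whose $\Gamma_*$-translates fill the tube $\{r\le R\}$. It follows that every
element of $\Gamma_N\setminus\Gamma_*$ moves $\{r<R\}$ off itself. So $\Gamma_*$ is the stabilizer of the axis,
and $\{r<R\}/\Gamma_*$ embeds in $\HH/\Gamma$ for every admissible $\Gamma$. Also $\Vol(D_N)\ge c$.

On $\HH/\Gamma$ we use the normalized measure $d\mu_0=\omega_N^{-1}dV_{g_0}$. Let $H_\Gamma$ be the Hilbert space of
$\Gamma$-invariant symmetric $2$-tensors with
\[
\|h\|^2=\int(|h|^2+|\nabla h|^2+|\nabla^2h|^2)\,d\mu_0<\infty .
\]
From now on $\nabla$ and the norms of tensors in Sobolev spaces refer to $g_0$ and $d\mu_0$.
We also allow the value $\Gamma=\infty$. It stands for invariance under all rotations about the axis, all
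translations along it, and the reflections $\theta\mapsto-\theta$, $z\mapsto-z$. In this case
$d\mu_0=\sinh r\cosh r\,dr$ on $[0,\infty)$. An element of $H_\infty$ supported in $\{r<R\}$ extends
by zero and by invariance to an element of $H_\Gamma$ with the same norm.

\begin{lemma}\label{lem local}
Let $\Gamma$ be admissible or $\infty$, let $f\ge0$ be $\Gamma$-invariant, and put $F(x)=\int_{B(x,1)}f\,dV_{g_0}$.
Then $\sup F\le C\int f\,d\mu_0$ and $\int F\,d\mu_0=\Vol(B(x,1))\int f\,d\mu_0$. Consequently, for every $\epsilon>0$,
\begin{equation}\label{eq Sobolev}
\|h\|_{C^0}+\|\nabla h\|_{L^4}+\|\nabla h\|_{L^2}\le\epsilon\|h\|+C_\epsilon\|h\|_{L^2},\qquad h\in H_\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
The identity is Fubini's theorem. For $\Gamma=\infty$ the bound on $F$ holds because $z$ varies by at most $2$ on
a unit ball. For admissible $\Gamma$ we have $F(x)\le n(x)\,\omega_N\int f\,d\mu_0$, where $n(x)$ is the number of
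$\sigma\in\Gamma_N$ with $d(x,\sigma x)\le2$. To bound $n(x)$ we may assume $x\in D_N$. Put $r_0=\min\{r(x),R-1\}$. The box
$[r_0,r_0+1]\times[0,\pi/N]\times[0,\ell]\subset D_N$ lies in $B(x,C)$ and has volume at least $c\,\omega_N$.
Its $\Gamma_N$-translates have disjoint interiors, so $n(x)\le C/\omega_N$.

The $C^0$-estimate in (\ref{eq Sobolev}) now follows from interpolation on unit balls of $\HH$. The rest follows from
$\|\nabla h\|_{L^4}^2\le C\|h\|_{C^0}\|h\|$ and $\|\nabla h\|_{L^2}^2\le C\|h\|_{L^2}\|h\|$, which come from integration by parts.
\end{proof}

\subsection{The gauge fixed functional}
For $g=g_0+h$ let $W=\operatorname{tr}_g(\nabla^g-\nabla)$ be DeTurck's vector field. It vanishes exactly when the
identity map from $g$ to $g_0$ is harmonic. For admissible $\Gamma$ we define, on the set of $h \in H_\Gamma$ with $g>0$,
\begin{equation}\label{eq Psi}
\Psi_\Gamma(h)=\omega_N^{-1}\big(\cE(g)-\cE(g_0)\big)-1+\|W\|_{H^1}^2 ,
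\end{equation}
where $\cE$ is computed on $\HH/\Gamma$. The part of the integrand of $\cE$ which is linear in $h$ is a divergence,
because $P(g_0)=0$. Discarding it, we get
\begin{equation}\label{eq integrand}
\Psi_\Gamma(h)=-1+\int e(h)\,d\mu_0 .
\end{equation}
Here $e(h)$ is a universal sum of terms $f(h)*T_1*T_2$, with $f$ smooth and each $T_i$ one of $h$, $\nabla h$,
$\nabla h*\nabla h$, $\nabla^2h$. We define $\Psi_\infty$ by (\ref{eq integrand}). By (\ref{eq Sobolev}) all these
functionals are smooth. Their derivatives of each order are bounded, independently of $\Gamma$, on the sets
\[
\mathcal{B}_A=\{h\in H_\Gamma:\ \|h\|\le A,\ g_0+h\ge A^{-1}g_0\}.
\]

Part (i) of the next lemma is a uniform version of the stability of hyperbolic metrics (cf. \cite{GV15}).

\begin{lemma}\label{lem Hessian}
Let $\Gamma$ be admissible or $\infty$, and let $\varphi\in H_\Gamma$.

\noindent (i) $d^2\Psi_\Gamma(0)(\varphi,\varphi)\ge c\|\varphi\|^2$.

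\noindent (ii) For $h\in\mathcal{B}_A$ we have $d^2\Psi_\Gamma(h)(\varphi,\varphi)\ge c_A\|\varphi\|^2-C_A\|\varphi\|_{L^2}^2$.
\end{lemma}

\begin{proof}
(i) Compactly supported tensors are dense in $H_\infty$, and an admissible $\Gamma$ has a torsion-free subgroup of finite
index. So it suffices to work on a closed hyperbolic manifold and to obtain a universal constant.
Let $\mathbf{L}$ be the linearization of $P$ at $g_0$. By (\ref{eq E}),
\[
d^2\cE(g_0)(\varphi,\varphi)=\int2|\mathbf{L}\varphi|^2+\langle\mathbf{L}\varphi,\varphi\rangle .
\]
We use York's decomposition $\varphi=\varphi_0+fg_0+\mathcal{L}_Xg_0$, with $\varphi_0$ trace-free and divergence-free. We have
\[
\mathbf{L}\varphi_0=\tfrac12(\nabla^*\nabla-2)\varphi_0,\quad
\mathbf{L}(fg_0)=\tfrac12\big((\Delta f)g_0-\nabla^2f\big)-fg_0,\quad \mathbf{L}(\mathcal{L}_Xg_0)=0 .
\]
The tensor $\mathbf{L}\varphi_0$ is again trace-free and divergence-free, so there are no cross terms.
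The Weitzenb\"ock formula for the Codazzi operator gives $\nabla^*\nabla\ge3$ on such tensors. With Bochner's formula we get
\[
d^2\cE(g_0)(\varphi,\varphi)\ge\int\tfrac1{18}|\nabla^*\nabla\varphi_0|^2+(\Delta f)^2+4|\nabla f|^2+3f^2
\ge c\|\varphi_0+fg_0\|_{H^2}^2 .
\]
Since $DW(\mathcal{L}_Xg_0)=-(\nabla^*\nabla+2)X$, we also have
$\|X\|_{H^3}\le C\|DW(\varphi)\|_{H^1}+C\|\varphi_0+fg_0\|_{H^2}$. The elliptic estimates used here come from
integration by parts, so their constants are universal. This proves (i).

(ii) In dimension $3$ the symbol of the linearization of $G$ at a covector $\xi \ne 0$ vanishes only on the tensors
$\xi\otimes X+X\otimes\xi$. The symbol of $DW$ is injective on these tensors. So the part of the Hessian which is
quadratic in $\nabla^2\varphi$ satisfies the Legendre-Hadamard condition. Its coefficients are uniformly H\"older
continuous by Lemma \ref{lem local}. We apply G{\aa}rding's inequality to a cutoff of $\varphi$ on each ball $B(x,1)$,
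and integrate over $x$ using Lemma \ref{lem local}. All remaining terms are bounded by $C_A\|\varphi\|$ times the left side of
(\ref{eq Sobolev}) for $\varphi$, plus $C_A\|\varphi\|\|\varphi\|_{L^2}$, and can be absorbed.
\end{proof}

\begin{lemma}\label{lem gauge}
For every $A$ there is $\epsilon_A>0$ with the following property. Let $\Gamma$ be admissible or $\infty$, and let
$h\in\mathcal{B}_A$ be a critical point of $\Psi_\Gamma$ with $\|W\|_{H^1}\le\epsilon_A$. Then $h$ is smooth, it lies in every $H^m$,
and $W=0$. In particular $h$ is critical for $\Psi_\Gamma-\|W\|^2_{H^1}$.
\end{lemma}

\begin{proof}
By averaging test tensors over the group, $h$ solves the Euler-Lagrange system weakly on $\HH$. In local coordinates this
system has the form
\[
\partial^2(\mathbf{a}(g)\partial^2g)=\partial^2(\partial g^2)+\partial(\partial^2g\,\partial g+\partial g^3)
+(\partial^2g)^2+\partial^2g\,\partial g^2+\partial g^4+\cdots,
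\]
where $\mathbf{a}(g)$ is elliptic and H\"older continuous, coefficients depending on $g$ are suppressed, and the dots are terms of
lower order. In dimension $3$ the right side lies in $W^{-2,t}$ for every $t<3$. Linear $L^t$-theory gives
$g\in W^{2,t}_{\rm loc}$, and iteration followed by Schauder theory gives $C^m$-bounds depending only on $A$ and $m$.
Since $0$ is also a solution, $h$ solves a linear elliptic system whose coefficients are bounded with all derivatives.
Hence $\|h\|_{H^m(B(x,1/2))}\le C\|h\|_{H^2(B(x,1))}$, and integration over $x$ gives $h\in H^m$. By
interpolation, $\|W\|_{C^1}$ is small when $\epsilon_A$ is small.

The naturality of $W$ as a function of the pair $(g,g_0)$ gives
\[
DW(\mathcal{L}_Xg)=\Delta_gX-(\operatorname{tr}_gg_0)X+g^{ij}\langle X,\partial_i\rangle\partial_j+\nabla_XW ,
\]
where $\Delta_g$ is the $g$-Laplacian on the bundle $(T\HH,g_0,\nabla)$. For $\epsilon_A$ small we get
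$-\int\langle DW(\mathcal{L}_Xg),X\rangle\ge c\|X\|_{H^1}^2$, the integral being taken with the normalized volume of $g$.
So there is an invariant vector field $X$, lying in every $H^m$, with $DW(\mathcal{L}_Xg)=W$. By diffeomorphism
invariance of $\cE$ (and approximation by compactly supported fields when $\Gamma=\infty$),
\[
0=d\Psi_\Gamma(h)(\mathcal{L}_Xg)=2\|W\|_{H^1}^2 . \qedhere
\]
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A mountain pass for invariant metrics}\label{sect mountain}

In this section we study the case $\Gamma=\infty$. We first work in the arclength gauge, where we prove an a priori bound
(Lemma \ref{lem bounded}) and the mountain pass theorem (Proposition \ref{prop mountain}). In
\S \ref{subsec change} we pass to the gauge $W=0$.

\subsection{The renormalized energy}
Let $\cV$ be the Hilbert space of functions on $(0,\infty)$ with
\[
\|u\|_{\cV}^2=\int_0^\infty(u'^2+u^2\coth^2r)\sinh r\cosh r\,dr<\infty .
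\]
The space $C_c^\infty(0,\infty)$ is dense in $\cV$. Each $u\in\cV$ satisfies $|u|\le Ce^{-r}\|u\|_\cV$, and
$e^ru\to0$ at both ends. We will use the following Hardy inequalities without further comment. For $j\ge1$ the operator
$f\mapsto r^{-j-1}\int_0^rt^jf\,dt$ is bounded on $L^2((0,1),r\,dr)$. The operators $f\mapsto\int_r^\infty f\,dt$ and
$f\mapsto e^{-2r}\int_1^re^{2t}f\,dt$ are bounded on $L^2((1,\infty),e^{2r}dr)$.

Let $\cY$ be the set of metrics
\[
g=e^{2\nu}dr^2+a^2d\theta^2+b^2dz^2,\qquad a=e^\xi\sinh r,\quad b=e^\eta\cosh r,
\]
with $\nu',\xi',\eta'\in\cV$, $\nu(0)=\xi(0)$, $\nu(\infty)=0$ and $\xi(\infty)=\eta(\infty)$. It is a Hilbert space in the
coordinates $(\nu,\xi,\eta)$. Writing the $H^2$-norm in polar coordinates, we see that the metrics $g_0+h$ with $h\in H_\infty$
are exactly those with $\xi(\infty)=0$, and that the change of coordinates is smooth. We put
\[
\cX=\{g\in\cY:\nu=0\},
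\]
and identify $\cX$ with $\cV\times\cV$ by $(u,v)=(\xi',\eta')$.

Let $\cG$ be the group of increasing diffeomorphisms $F$ of $[0,\infty)$ with $(\log F')'\in\cV$ and $F'(\infty)=1$,
topologized by $(\log F')'$. Pullback by $F$ is a continuous affine automorphism of $\cY$. This action is jointly continuous
and inversion in $\cG$ is continuous, by the Hardy inequalities and the density of $C_c^\infty$ in $\cV$.
The arclength $s=\int_0^re^\nu$ belongs to $\cG$. Hence reparametrization by arclength is a continuous map
$\Pi:\cY\to\cX$.

From now on a prime denotes $d/ds$, so that $a(0)=0$ and $a'(0)=1$. We set
\[
p=\frac{a'}a,\quad q=\frac{b'}b,\quad \alpha=p'+p^2,\quad\beta=q'+q^2,\quad\gamma=pq,\quad d\mu=ab\,ds .
\]
The eigenvalues of $G$ are $\alpha,\beta,\gamma$, and the integrand of $\cE$ is $L=\alpha^2+\beta^2+\gamma^2+1$.
Differentiating $ab(p+q-1)$ we find
\begin{equation}\label{eq renormalize}
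\int_0^TL\,d\mu-2ab(p+q-1)\big|_{s=T}=\int_0^T\big(|P|^2-2(p-1)(q-1)\big)\,d\mu-2b(0).
\end{equation}
We define the renormalized energy $\Phi(g)$ as the limit of (\ref{eq renormalize}) as $T\to\infty$. The right side shows that
$\Phi$ is smooth on $\cY$, that it is $\cG$-invariant, and that $\Phi(g_0)=-1$. Moreover
\begin{equation}\label{eq Psi Phi}
\Psi_\infty(h)=\Phi(g_0+h)+\|W\|^2_{H^1},
\end{equation}
for compactly supported $h$ by (\ref{eq renormalize}), and in general by density.

By a \emph{profile} we mean a pair $(a,b)$ obtained from an element of $\cX$ by multiplying $b$ by a positive constant.
This does not change $(u,v)$. The same formula defines $\Phi$ for profiles, and $\Phi$ is homogeneous of degree one in $b$.

\subsection{A sum of squares identity}
Put $\Theta=\frac12(p+q+p^3+q^3)$, $x=\frac12(p+q)$ and $y=\frac12(p-q)$. Since
\[
(\Theta ab)'=\big(\Theta_p(\alpha-p^2)+\Theta_q(\beta-q^2)+(p+q)\Theta\big)ab ,
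\]
completing the squares in $\alpha$ and $\beta$ gives
\begin{equation}\label{eq squares}
L\,ab=(\Theta ab)'+Q\,ab ,
\end{equation}
where
\[
Q=\Big(\alpha-\frac{1+3p^2}4\Big)^2+\Big(\beta-\frac{1+3q^2}4\Big)^2
+\frac78(x^2-1)^2+\frac14y^2+\frac{13}4x^2y^2+\frac{23}8y^4 .
\]
In particular $Q\ge0$ and
\begin{equation}\label{eq comparable}
1+Q\asymp L+p^4+q^4 .
\end{equation}
The function $\Theta-2(p+q-1)$ vanishes to second order at $(1,1)$. So for every $T>0$,
\begin{equation}\label{eq Phi T}
\Phi=\int_0^TL\,d\mu-\Theta ab\big|_{s=T}+\int_T^\infty Q\,d\mu .
\end{equation}

We call $I=[t,t+d]$ a \emph{test interval} if $0<d\le\min\{t,1\}$. We define
\[
\fm(I)=\int_I(d^{-4}+Q)\,d\mu,\qquad V=\mu([0,2]).
\]
Let $\psi=\chi^4$, where $\chi$ increases from $0$ to $1$ across $I$ and $|\chi^{(j)}|\le Cd^{-j}$.

\begin{lemma}\label{lem test}
There is $c_0>0$ such that the following hold for every profile and every test interval.

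\noindent (i) $\int_0^tL\,d\mu+\int_{t+d}^\infty Q\,d\mu\le\Phi+Cd^{-4}\mu(I)$.

\noindent (ii) $c_0V\le\Phi+C\fm(I)$.

\noindent (iii) The variation $Y_I=(\delta\xi,\delta\eta)=(\frac12\psi,1-\frac12\psi)$ is tangent to $\cX$, and
$|d\Phi(Y_I)-\Phi|\le C\fm(I)$.
\end{lemma}

\begin{proof}
(i) Averaging (\ref{eq Phi T}) with the weight $\psi'(T)$ gives $\Phi=\int\big((1-\psi)L+\psi Q-\psi'\Theta\big)d\mu$.
On $I$ we have $|\psi'\Theta|\le Cd^{-1}\chi^3(1+Q)^{3/4}\le\psi Q+Cd^{-4}$.

(ii) The function $w=(ab)^{1/4}$ satisfies
\begin{equation}\label{eq w}
|w'|=\tfrac12|x|w\le C(1+Q)^{1/4}w .
\end{equation}
Choose $s_1\in I$ with $w(s_1)^4\le\fm(I)$. If $s_1<2$, Gronwall's inequality gives
$w^4\le C\fm(I)+C\int_{t+d}^\infty Q\,d\mu$ on $[s_1,2]$. Since $L\ge1$, the claim follows from (i).

(iii) We have $\delta\xi(0)=0$ and $\delta\xi(\infty)=\delta\eta(\infty)$, so $Y_I$ is tangent to $\cX$. This variation multiplies $ab$ by a
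constant, and it changes $p$ and $q$ only on $I$. By (\ref{eq Phi T}) with $T>t+d$,
\[
d\Phi(Y_I)=\Phi+\int_I\big(\alpha(\psi''+2p\psi')-\beta(\psi''+2q\psi')+\gamma(q-p)\psi'\big)d\mu .
\]
Now we use (\ref{eq comparable}).
\end{proof}

\subsection{An a priori bound}
The next lemma says that a profile can only degenerate by forming a thin neck.

\begin{lemma}\label{lem bounded}
For every $A>0$ the profiles with $\Phi\le A$, $V\le A$, and $\fm(I)\ge1/A$ for all test intervals $I$, have
$(u,v)$ bounded in $\cV\times\cV$.
\end{lemma}

\begin{proof}
In this proof the constants depend on $A$.

Step 1: the region near the axis. By Lemma \ref{lem test}(i) with $I=[1,2]$ we have $\int_0^1L\,d\mu\le C$.
Let $b_0=b(0)$. As long as
\begin{equation}\label{eq cap}
\tfrac12\le a'\le2,\qquad \tfrac12b_0\le b\le2b_0
\end{equation}
holds on $[0,s]\subset[0,1]$, the equations $a''=\alpha a$ and $b'=\gamma ab/a'$ and the Cauchy-Schwarz inequality give
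\[
|a'(s)-1|+|b(s)/b_0-1|\le Cs/\sqrt{b_0}.
\]
So (\ref{eq cap}) holds on $[0,\rho]$ with $\rho=c\min\{1,\sqrt{b_0}\}<1$. From $V\le A$ we get $b_0\le C$, and hence
$b_0\asymp\rho^2$. Lemma \ref{lem test}(i) with $I=[\rho/2,\rho]$ now gives
\begin{equation}\label{eq Q bound}
\int_\rho^\infty Q\,d\mu\le C .
\end{equation}

Step 2: lower bounds for $\rho$ and $ab$. By (\ref{eq w}), (\ref{eq Q bound}) and Gronwall's inequality,
\begin{equation}\label{eq w4}
\int_{s_0}^{s_0+1}w'^4\,ds\le C\big(1+w(s_0)^4\big)\quad\text{for }s_0\ge\rho .
\end{equation}
Since $w(\rho)^4\le C\rho^3$, Hardy's inequality in $L^4$ gives
\[
\int_\rho^1s^{-4}w^4\,ds\le C\rho^{-3}w(\rho)^4+C\int_\rho^1w'^4\,ds\le C .
\]
Hence the sum of $\fm(I)$ over the intervals $I=[2^j\rho,2^{j+1}\rho]\subset[\rho,1]$ is bounded. Each term is at least $1/A$, so
$\rho\ge c$.

Next let $s_0\ge\rho$ and $w(s_0)\le1$. Put $I_j=[s_0+2^{-j}\rho,s_0+2^{1-j}\rho]$. Applying Hardy's inequality to $w-w(s_0)$, and using
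(\ref{eq Q bound}) and (\ref{eq w4}), we get for every $n \ge 1$
\[
n/A\le\sum_{j=1}^n\fm(I_j)\le C+C\,8^nw(s_0)^4 .
\]
A fixed large $n$ gives $w(s_0)\ge c$. Thus $ab\ge c$ on $[\rho,\infty)$.

Step 3: the region $s\ge\rho$. We now have $\int_\rho^\infty Q\,ds\le C$. By (\ref{eq comparable}), $p$ and $q$ are bounded in
$H^1$ on unit intervals, so they are bounded and uniformly H\"older continuous. Let $s_*\ge\rho$ be the least number such that
$x\ge\frac12$ on $[s_*,\infty)$.

If $|x(s)|\le\frac12$, then $Q\ge c$ on $[s,s+c]$, and (\ref{eq Q bound}) gives $ab(s)\le C$. The maximum of $ab$ on
$[\rho,s_*]$ is attained at $\rho$ or at such a point, because $(ab)'=2x\,ab$. So $ab\le C$ on $[\rho,s_*]$. By (\ref{eq squares}),
\[
c(s_*-\rho)\le\int_\rho^{s_*}L\,d\mu=\Theta ab\big|_\rho^{s_*}+\int_\rho^{s_*}Q\,d\mu\le C .
\]
On $[s_*,\infty)$ we have $(p-1)^2+(q-1)^2+p'^2+q'^2\le CQ$ and $ab\ge ce^{s}$. Hence $p-1$ and $q-1$ are bounded in $L^1(ds)$, and
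$ab\asymp e^{2s}$. As $u=p-\coth s$ and $v=q-\tanh s$, this bounds the part of the norm of $(u,v)$ coming from $[\rho,\infty)$.

Step 4: the region $s\le\rho$. Here $d\mu\asymp s\,ds$, and $\alpha,\beta,\gamma$ are bounded in $L^2(s\,ds)$. We have
$|q|/s\le C|\gamma|$ and $b'^2\le2\int|b'b''|\,ds\le C$. So $q/s$ and $q'=\beta-q^2$ are bounded in $L^2(s\,ds)$. The function
\[
\tilde p=p-\frac1s=\frac1{sa}\int_0^st\,\alpha a\,dt
\]
is bounded by the Cauchy-Schwarz inequality, and $\tilde p/s$ is bounded in $L^2(s\,ds)$ by Hardy's inequality. The same then holds for
$\tilde p'=\alpha-2\tilde p/s-\tilde p^2$. The lemma is proved.
\end{proof}

\subsection{The mountain pass}
By Lemma \ref{lem test}(ii), a profile with $\Phi\le c_0V/2$ has $\fm(I)\ge cV$ for all $I$. Scaling $b$ so that $V=1$ and applying
Lemma \ref{lem bounded}, we find a number $A_0$ such that
\begin{equation}\label{eq sublevel}
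\Phi\le c_0V/2\quad\Longrightarrow\quad\|(u,v)\|<A_0 .
\end{equation}
On bounded subsets of $\cX$ the functions $\xi$ and $\eta$ are bounded, so $V$ is bounded below. Hence $\Phi\ge c_1>0$ on the sphere of
radius $A_0$ in $\cX$. The center of this sphere is $g_0$.

Next we find a point outside the sphere with small energy. Take $(p,q)$ equal to $(\coth s,\tanh s)$ on $(0,1]$, to $(-2,1)$ on
$[2,T]$, and to $(1,1)$ on $[T+1,\infty)$, with fixed interpolations in between. If $b(0)=1$, then $ab\le Ce^{-s}$ on $[0,T+1]$, and
$\Phi\le C$ by (\ref{eq Phi T}). To obtain an element of $\cX$ we multiply $b$ by $\lim_{s\to\infty}a/b\le Ce^{-3T}$. For large $T$
this gives $\hat g\in\cX$ outside the sphere with $\Phi(\hat g)<c_1/2$. We define
\begin{equation}\label{eq level}
c_*=\inf\max\Phi\ \ge c_1>0,
\end{equation}
where the maximum is over a continuous path in $\cX$ from $g_0$ to $\hat g$, and the infimum is over all such paths.

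\begin{proposition}\label{prop mountain}
The set $K$ of critical points of $\Phi|_\cX$ at the level $c_*$ is compact and nonempty. For every neighborhood $U_0$ of $K$ there is
$\epsilon_0>0$ with the following property. For every $\epsilon>0$ there is a path from $g_0$ to $\hat g$ on which
$\Phi<c_*+\epsilon$, and on which $\Phi<c_*-\epsilon_0$ outside $U_0$.
\end{proposition}

\begin{proof}
We give $\cX$ the Finsler structure
\[
\|Y\|_g=\sup|\delta\xi|+\sup|\delta\eta|
+\Big(\int\big(\delta u'^2+\delta v'^2+(\delta u^2+\delta v^2)\coth^2s\big)d\mu\Big)^{1/2}.
\]
It is equivalent to the Hilbert norm wherever $\xi$ and $\eta$ are bounded. They stay bounded along paths of finite length, so it is complete.

We use the deformation lemma (\cite[Chapter II, Theorems 3.4 and 3.11]{Str08}) in the following form. Let $\Phi$ be $C^1$ on a
complete Finsler manifold, and assume the Palais-Smale condition at the levels near $c_*$. Given $\bar\epsilon>0$ and a neighborhood $U_0$ of $K$, which may be
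empty if $K$ is, there are $\epsilon_0>0$ and a continuous map which does not increase $\Phi$, fixes $\{\Phi\le c_*-\bar\epsilon\}$, and sends
$\{\Phi<c_*+\epsilon_0\}$ into $\{\Phi<c_*-\epsilon_0\}\cup U_0$. All our claims follow from this, once we verify the Palais-Smale condition at
positive levels.

So let $\Phi(g_j)$ converge to a positive number and let $\|d\Phi\|_{g_j}\to0$. The terms with $\Phi\le c_0V/2$ are bounded by (\ref{eq sublevel}).
The other terms have $V\le C$. Since $\|Y_I\|_g\le C(1+\fm(I)^{1/2})$, Lemma \ref{lem test}(iii) gives $\fm(I)\ge c$ for all $I$ when $j$ is
large. By Lemma \ref{lem bounded} the whole sequence is bounded.

After passing to a subsequence, $g_j$ converges weakly to some $g\in\cX$. Let $(\bar u_j,\bar v_j)$ be the difference of $g_j$ and $g$. It tends to
zero pointwise and is dominated by $Ce^{-s}$. So $\xi_j$ and $\eta_j$ converge uniformly, and $u_j^2$, $v_j^2$, $u_jv_j$ converge in $L^2(d\mu)$. We have
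\begin{gather*}
(\alpha-1,\beta-1,\gamma-1)=\mathbf{B}(u,v)+(u^2,v^2,uv),\\
\mathbf{B}(u,v)=(u'+2u\coth s,\ v'+2v\tanh s,\ u\tanh s+v\coth s).
\end{gather*}
Using the right side of (\ref{eq renormalize}), and then integration by parts and dominated convergence, we get
\begin{align*}
\tfrac12d\Phi(g_j)(\bar u_j,\bar v_j)&=\int\big(|\mathbf{B}(\bar u_j,\bar v_j)|^2-2\bar u_j\bar v_j\big)d\mu+o(1)\\
&=\int\Big(\bar u_j'^2+\bar v_j'^2+\Big(\frac4{\sinh^2s}+\tanh^2s\Big)\bar u_j^2+\bar v_j^2\coth^2s\Big)d\mu+o(1).
\end{align*}
The left side tends to zero, so $g_j\to g$ in $\cX$.
\end{proof}

\subsection{Change of gauge}\label{subsec change}
We first show that no equation is lost by fixing the arclength. Let $X=X(r)\partial_r$, with $X$ smooth, linear near $0$ and constant near infinity.
Its flow lies in $\cG$. Therefore
\begin{equation}\label{eq Lie}
d\Phi(g)(\mathcal{L}_Xg)=0\quad\text{whenever $\mathcal{L}_Xg$ is tangent to }\cY .
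\end{equation}

\begin{lemma}\label{lem critical}
(i) A critical point of $\Phi|_\cX$ is a critical point of $\Phi$ on $\cY$.

\noindent (ii) If $h\in H_\infty\cap H^3$ is critical for $h\mapsto\Phi(g_0+h)$, then $\Pi(g_0+h)$ is critical for $\Phi|_\cX$.
\end{lemma}

\begin{proof}
(i) On $(0,\infty)$ the Euler-Lagrange equations read
\[
\alpha'=(p-q)\alpha+q\gamma-j_1,\quad\beta'=(q-p)\beta+p\gamma-j_2,\quad(ab\,j_1)'=(ab\,j_2)'=\tfrac12L\,ab .
\]
Near the axis $ab\,j_i$ is bounded, so $s\alpha'$ and $s\beta'$ lie in $L^2(d\mu)$ there. Near infinity we have
$(ab(j_i-1))'=ab(\frac12L-p-q)$, where $\frac12L-p-q\in L^2(d\mu)+L^1(d\mu)$. So $j_i-1$, $\alpha'$ and $\beta'$ lie in $L^2(d\mu)$ near infinity.
It follows that $u''\tanh s$ and $v''\tanh s$ belong to $L^2(d\mu)$. Hence
$\mathcal{L}_Xg=(X',Xp,Xq)$, written in the coordinates $(\nu,\xi,\eta)$, is tangent to $\cY$ for every $X$ as above. These tensors and the tangent space of
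$\cX$ span a dense subspace of $\cY$. Now we use (\ref{eq Lie}).

(ii) Let $X$ vanish near $0$ and equal $\partial_r$ near infinity. Since $h\in H^3$, the tensor $\mathcal{L}_Xg$ is tangent to $\cY$, and it has
$\delta\xi(\infty)=1$. By (\ref{eq Lie}), $g_0+h$ is critical on $\cY$. Criticality is preserved by $\cG$.
\end{proof}

\begin{lemma}\label{lem harmonic}
For each $g\in\cX$ there is a unique $h=\Lambda(g)\in H_\infty$ with $\Pi(g_0+h)=g$ and $W(g_0+h)=0$. The map $\Lambda:\cX\to H_\infty$ is continuous.
\end{lemma}

\begin{proof}
We look for the new coordinate $r=F(s)$. We need $F\in\cG$ and $F-s\to\xi(\infty)$, and $W=0$ becomes the harmonic map equation
\begin{equation}\label{eq harmonic}
F''+(p+q)F'=U_r(s,F),\qquad U(s,r)=\frac{\sinh^2r}{2a^2}+\frac{\cosh^2r}{2b^2}.
\end{equation}
Fix a smooth $\chi$ equal to $0$ near $0$ and to $1$ near infinity. Put $F_0=s+\xi(\infty)\chi$ and $F=F_0+\zeta$.
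Every $F$ as above has $\zeta\in\cV$. By the Hardy inequalities, $\tau=F_0''+(p+q)F_0'-U_r(s,F_0)$ belongs to $\cV$. Equation (\ref{eq harmonic}) is the
Euler-Lagrange equation on $\cV$ of
\[
\int\Big(\tfrac12\zeta'^2+U(s,F_0+\zeta)-U(s,F_0)-U_r(s,F_0)\zeta-\tau\zeta\Big)d\mu .
\]
Since $U_{rr}\ge a^{-2}$, this functional is strictly convex and coercive. So it has a unique critical point $\zeta$.

Near the axis $F$ defines a continuous weakly harmonic map from an $H^2$-metric, so elliptic regularity shows that the vector field
$\zeta\partial_s$ is in $H^3$ there. Near infinity the same follows by differentiating (\ref{eq harmonic}). Equivalently, $\zeta''\in\cV$.

By the maximum principle $F\ge0$. Then $ab\,F'$ is nondecreasing and vanishes at $0$. By uniqueness for ordinary differential equations, $F$ cannot vanish
on an interval, so $F'>0$ for $s>0$. Near $0$, equation (\ref{eq harmonic}) has the form
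\[
F''+\big(s^{-1}+O(1)\big)F'-\big(s^{-2}+O(s^{-1})\big)F=0 ,
\]
and $s+s^{3/2}$ is a subsolution. Hence $F'(0)>0$, and $F\in\cG$.

Finally, the difference of the two sides of (\ref{eq harmonic}) is the tension field of the map. It is a smooth function of
$(g,\zeta\partial_s)\in\cX\times H^3$ with values in $H^1$. Its derivative in $\zeta$ is $\partial_s^2+(p+q)\partial_s-U_{rr}$, which is an isomorphism by
coercivity and elliptic regularity. By the implicit function theorem $F\in\cG$ depends continuously on $g$, and so does $\Lambda(g)$.
\end{proof}

We set $\cK=\Lambda(K)$. By Lemma \ref{lem critical}(i) and (\ref{eq Psi Phi}), this is a compact set of critical points of $\Psi_\infty$, on which
$W=0$ and $\Psi_\infty=c_*$. The tensor $P$ does not vanish identically at any point of $\cK$. Indeed, $P=0$ forces $a=\sinh s$ and $b=\cosh s$, and then $\Phi=-1$.

%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gluing and proofs of the main theorems}\label{sect gluing}

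In this section we reduce $\Psi_\Gamma$ near $\cK$ to a function of finitely many variables, and we show that this function has a critical point.
Below $o(1)$ denotes a quantity which tends to zero as $N\to\infty$, uniformly over admissible $\Gamma$.

\subsection{Convexity in finite codimension}
Let $\chi$ be smooth with $0\le\chi\le1$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\varphi\in H_\Gamma$ let $\bar\varphi$ be its average
over the rotations and translations of the tube $\{r<R\}$. We define uniformly bounded maps $\sT:H_\infty\to H_\Gamma$ and $\sA:H_\Gamma\to H_\infty$ by
\[
\sT k=\chi(r-R+3)\,k,\qquad\sA\varphi=\chi(r-R+2)\,\bar\varphi .
\]
For $\Gamma=\infty$ both are the identity. We may also regard $\sT k$ as an element of $H_\infty$, and then $\sT k\to k$ uniformly on compact sets. By
(\ref{eq integrand}) and invariance,
\begin{equation}\label{eq transplant}
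\Psi_\Gamma(\sT k)=\Psi_\infty(\sT k),\qquad d\Psi_\Gamma(\sT k)=d\Psi_\infty(\sT k)\circ\sA .
\end{equation}
If $Z\subset H_\infty$ is a finite dimensional space of compactly supported tensors, then for large $N$ it is also a subspace of $H_\Gamma$.
Both $\sT$ and $\sA$ fix $Z$ and preserve orthogonality to $Z$.

\begin{lemma}\label{lem convex}
There are $\delta,\kappa,\rho>0$ and a finite dimensional space $Z_0\subset H_\infty$ of compactly supported tensors with the following property.
Let $\Gamma=\infty$, or let $\Gamma$ be admissible with $N$ large. If $h\in H_\Gamma$ and $\dist(h,\sT\cK)\le2\delta$, then

\noindent (i) $d^2\Psi_\Gamma(h)(\varphi,\varphi)\ge\kappa\|\varphi\|^2$ for all $\varphi\perp Z_0$,

\noindent (ii) $h\in\mathcal{B}_A$ and $\|W\|_{H^1}\le\epsilon_A$, for a fixed $A$ and with $\epsilon_A$ as in Lemma \ref{lem gauge},

\noindent (iii) $\int_{\{r\le\rho\}}|P|_g^2\,d\mu_0\ge\kappa$ for $g=g_0+h$.
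\end{lemma}

\begin{proof}
By compactness of $\cK$ and the uniform bounds for derivatives, (ii) and (iii) hold for small $\delta,\kappa$ and large $\rho$. For the same reason it suffices
to prove (i) for $h=\sT k$ with $k\in\cK$.

Choose functions $\chi_1,\chi_2$ of $r$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ for $r\le\rho/2$, $\chi_1=0$ for $r\ge\rho$, and the first two derivatives
are $O(1/\rho)$. We extend $\chi_2$ by $1$ outside the tube. Up to an error $C\rho^{-1}\|\varphi\|^2$, both the Hessian and $\|\varphi\|^2$ are the sums of their values on
$\chi_1\varphi$ and $\chi_2\varphi$. For large $\rho$, the tensor $\sT k$ agrees on the support of $\chi_2$ with a tensor of small norm, uniformly for $k\in\cK$.
So Lemma \ref{lem Hessian}(i) applies to $\chi_2\varphi$, with a smaller constant. We apply Lemma \ref{lem Hessian}(ii) to $\chi_1\varphi$. For a fixed large $\rho$ we obtain
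\begin{equation}\label{eq almost convex}
d^2\Psi_\Gamma(\sT k)(\varphi,\varphi)\ge c\|\varphi\|^2-C\|\varphi\|^2_{L^2(r\le\rho)} .
\end{equation}

The periods of $\varphi$ in $\theta$ and $z$ are $2\pi/N$ and $2\ell_N$. By the Poincar\'e inequality along the orbits,
\[
\|\varphi-\bar\varphi\|_{L^2(r\le\rho)}\le C_\rho N^{-1}\|\varphi\| .
\]
The restriction map $H_\infty\to L^2(r\le\rho)$ is compact. So we can choose $Z_0$ to make its norm on $Z_0^\perp$ as small as we like.
If $\varphi\perp Z_0$, then $\sA\varphi\perp Z_0$, and $\sA\varphi=\bar\varphi$ on $\{r\le\rho\}$. Hence the last term of (\ref{eq almost convex}) can be absorbed.
\end{proof}

\subsection{Finite dimensional reduction}
Fix a small number $\iota>0$. Choose a finite dimensional space $Z\supset Z_0$ of compactly supported tensors with $\dist(k,Z)<\iota$ for all $k\in\cK$. Put
\[
\Omega_j=\{v\in Z:\dist(v,\cK)<j\iota\}.
\]
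Let $v\in\bar\Omega_4$. By (\ref{eq transplant}), $\|d\Psi_\Gamma(v)\|\le C\iota$ for large $N$, with $C$ independent of $\iota$ and $Z$. By Lemma \ref{lem convex}(i), the function
$w\mapsto\Psi_\Gamma(v+w)$ is uniformly convex on $\{w\perp Z,\ \|w\|\le\delta\}$. If $\iota$ is small, its minimizer $w_\Gamma(v)$ is interior and depends smoothly on $v$, and
\begin{equation}\label{eq w small}
\|w_\Gamma(v)\|\le C\iota .
\end{equation}
We define
\[
k_\Gamma(v)=v+w_\Gamma(v),\qquad f_\Gamma(v)=\Psi_\Gamma(k_\Gamma(v)).
\]
If $v$ is critical for $f_\Gamma$, then $k_\Gamma(v)$ is critical for $\Psi_\Gamma$. By (\ref{eq w small}) we may fix $\iota<\delta/8$ so small that, for large $N$,
\begin{equation}\label{eq near level}
|f_\Gamma-c_*|\le\tfrac14(c_*+1)\quad\text{on }\bar\Omega_4 .
\end{equation}

\begin{lemma}\label{lem reduced}
(i) $\|f_\Gamma-f_\infty\|_{C^1(\bar\Omega_4)}=o(1)$.

\noindent (ii) The function $f_\infty$ has no critical point at the level $c_*$ in $\bar\Omega_4\setminus\Omega_3$.
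\end{lemma}

\begin{proof}
(i) The set $k_\infty(\bar\Omega_4)$ is compact, and $d\Psi_\infty(k_\infty(v))$ vanishes on $Z^\perp$. By (\ref{eq transplant}), the restriction of
$d\Psi_\Gamma(\sT k_\infty(v))$ to $Z^\perp$ has norm $o(1)$. Uniform convexity gives $\|k_\Gamma(v)-\sT k_\infty(v)\|=o(1)$. Since
$df_\Gamma(v)=d\Psi_\Gamma(k_\Gamma(v))|_Z$, the claim follows from (\ref{eq transplant}).

(ii) Let $v \in \bar\Omega_4$ be critical at the level $c_*$, and let $h=k_\infty(v)$. By Lemmas \ref{lem convex}(ii) and \ref{lem gauge}, $W=0$ and $h\in H^3$. By Lemma
\ref{lem critical}(ii), $\Pi(g_0+h)\in K$. The uniqueness in Lemma \ref{lem harmonic} gives $h\in\cK$. As $v$ is the orthogonal projection of $h$ to $Z$, we get $v\in\Omega_1$.
\end{proof}

\begin{proposition}\label{prop critical}
If $N$ is large and $\Gamma$ is admissible, then $f_\Gamma$ has a critical point in $\bar\Omega_4$.
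\end{proposition}

\begin{proof}
By Lemma \ref{lem reduced} there are $\epsilon_1,\kappa_1>0$ such that, for large $N$, we have $|\nabla f_\Gamma|\ge\kappa_1$ at all points of $\bar\Omega_4\setminus\Omega_3$ where
$|f_\Gamma-c_*|\le\epsilon_1$. Let $\epsilon=\min\{\epsilon_1,\kappa_1\iota/4\}$, and let $e_\Gamma=\sup|f_\Gamma-f_\infty|$. The set
\[
U=\{g\in\cX:\ \dist(\Lambda(g),\cK)<\iota,\ \ \Phi(g)>c_*/2\}
\]
is an open neighborhood of $K$ which contains neither $g_0$ nor $\hat g$. Choose a continuous function $\vartheta:\cX\to[0,1]$, supported in $U$ and equal to $1$ on a neighborhood
$U_0$ of $K$. By Proposition \ref{prop mountain} we can fix a path from $g_0$ to $\hat g$ on which $\Phi<c_*+\epsilon/2$, and on which $\Phi<c_*-\epsilon_0$ outside $U_0$.
None of these choices depends on $N$ or $\Gamma$. We take $N$ so large that $2e_\Gamma<\min\{\epsilon,\epsilon_0\}$.

Suppose that $f_\Gamma$ has no critical point in $\bar\Omega_4$. We will push the path below the level $c_*$.

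Let $v\in\Omega_3$ and $f_\Gamma(v)\le c_*+\epsilon$. We follow the flow of $-\nabla f_\Gamma/|\nabla f_\Gamma|^2$ from $v$ for the time
$\max\{0,f_\Gamma(v)-c_*+\epsilon\}\le2\epsilon$. Along it $f_\Gamma$ decreases at unit rate. Crossing $\Omega_4\setminus\Omega_3$ would take time at least $\kappa_1\iota>2\epsilon$, so the
trajectory stays in $\Omega_4$. We obtain a curve $v_t$, $t\in[0,1]$, which depends continuously on $v$ and satisfies $v_0=v$ and
\[
f_\Gamma(v_t)\le f_\Gamma(v),\qquad f_\Gamma(v_1)\le c_*-\epsilon .
\]

Now let $g\in U$ and $\Phi(g)<c_*+\epsilon/2$. Let $v$ be the orthogonal projection of $\Lambda(g)$ to $Z$. Then $\|\Lambda(g)-v\|<2\iota$, $v\in\Omega_3$, and
$f_\infty(v)\le\Psi_\infty(\Lambda(g))=\Phi(g)$. In particular $f_\Gamma(v)\le c_*+\epsilon$. We move in $H_\infty$ first along the segment from $\Lambda(g)$ to $k_\infty(v)$, on which
$\Psi_\infty\le\Phi(g)$ by convexity, and then along $k_\infty(v_t)$. We map this curve to $\cX$ by $h\mapsto\Pi(g_0+h)$. By (\ref{eq Psi Phi}) the result is a homotopy $H(g,t)$, continuous in
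$(g,t)$, with
\[
H(g,0)=g,\qquad\Phi(H(g,t))\le\Phi(g)+2e_\Gamma,\qquad\Phi(H(g,1))\le c_*-\epsilon+e_\Gamma .
\]

Replace each point $g\in U$ of the fixed path by $H(g,\vartheta(g))$. This gives a continuous path with the same end points. The points coming from $U_0$ have
$\Phi\le c_*-\epsilon+e_\Gamma$, and all others have $\Phi\le c_*-\epsilon_0+2e_\Gamma$. This contradicts (\ref{eq level}).
\end{proof}

\subsection{Proof of Theorem \ref{thm orbifold}}
Let $v$ be the critical point given by Proposition \ref{prop critical}, and let $g=g_0+k_\Gamma(v)$. By Lemmas \ref{lem convex}(ii) and \ref{lem gauge}, $g$ is smooth, $W=0$, and $g$ is critical for
$\cE$ among $\Gamma$-invariant metrics. The gradient of $\cE$ at $g$ is itself $\Gamma$-invariant, so it vanishes. Thus Lemma \ref{lem E} applies on every closed manifold covering $\HH/\Gamma$.
By (\ref{eq Psi}) and Lemma \ref{lem E},
\[
4\big(\Vol(\HH/\Gamma,g)-\Vol(\HH/\Gamma,g_0)\big)=\omega_N\big(f_\Gamma(v)+1\big).
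\]
Together with (\ref{eq near level}), this gives (\ref{eq volume excess}) with $\lambda=\frac3{16}(c_*+1)$.

Suppose that the scalar curvature of $g$ is constant. Then $|P|_g$ is constant by Lemma \ref{lem E}. We have $\int|P|_g^2\,d\mu_0\le C$, while the total measure is at least
$\Vol(D_N)/\omega_N\ge cN^2$. So $|P|_g^2\le CN^{-2}$. For large $N$ this contradicts Lemma \ref{lem convex}(iii). The theorem is proved. \hfill $\square$

\subsection{Proof of Theorem \ref{thm main}}
Fix $N\ge N_0$. We first check that $\Gamma_*$ is an intersection of admissible groups. Let $\sigma_0$ be the half-turn about the axis, so that $\Gamma_*$ is the centralizer of $\sigma_0$ in $\Gamma_N$.
The group generated by $\Gamma_N$ and $\sigma_0$ is finitely generated and linear, so it is residually finite by Malcev's theorem. If $\sigma\in\Gamma_N\setminus\Gamma_*$, the commutator
$[\sigma,\sigma_0]$ survives in some finite quotient. The elements of $\Gamma_N$ which commute with $\sigma_0$ in this quotient form an admissible group which does not contain $\sigma$.

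Since $\Gamma_*$ has infinite index in $\Gamma_N$, there are therefore admissible groups $\Gamma^1\subsetneq\Gamma^2\subsetneq\cdots\subsetneq\Gamma^J$. By Selberg's lemma, $\Gamma^1$ contains a torsion-free
orientation preserving subgroup $\Gamma'$ of finite index. Let $M=\HH/\Gamma'$, and let $g_j$ be the metric on $M$ given by Theorem \ref{thm orbifold} for $\Gamma^j$. It is critical for $\cF$ and has
non-constant scalar curvature. With $d_j=[\Gamma^j:\Gamma']$ we have
\[
\lambda\omega_Nd_j\le\Vol(M,g_j)-\Vol(M,g_0)\le\tfrac53\lambda\omega_Nd_j .
\]
As $d_{j+1}\ge2d_j$, the volumes of $g_0,g_1,\dots,g_J$ are strictly increasing. Also $\Vol(M,g_0)\ge d_J\Vol(D_N)\ge c\,d_J$, so
\[
\Vol(M,g_J)\le(1+CN^{-2})\Vol(M,g_0).
\]
Finally $\cF(g_j)=12\Vol(M,g_j)^{4/3}$ for $j=0,\dots,J$. Taking $N$ large finishes the proof. \hfill $\square$

%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
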